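\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm, amssymb, amsmath}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\diam}{\operatorname{diam}}
\numberwithin{equation}{section}

\title[Free energy of vectorial gradient models]{Free energy of vectorial gradient models: smoothness and Conlon--Spencer bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider gradient fields $\phi:\mathbb{Z}^d\to\R^m$, $d\ge 2$, with a uniformly convex Hamiltonian of arbitrary ellipticity ratio. In the first and main part we prove that the surface tension is infinitely differentiable, and even of Gevrey class, jointly in the tilt and in a coupling constant. The potential is only assumed to be $C^{1,1}$. In particular, the lattice dipole gas has no phase transition of finite order in the whole range of activities in which its sine-Gordon action is uniformly convex. In the second part we prove the two-dimensional strong central limit theorem of Conlon and Spencer for systems, with no restriction on the ellipticity ratio. For analytic potentials it holds also for complex exponents.
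\end{abstract}
\maketitle

\section{Introduction}
This work concerns random fields $\phi:\mathbb{Z}^d\to\R^m$ with formal weight $\exp(-\sum_xV(\xi+\nabla\phi(x)))$, and their free energy per site $\sigma(\xi)$, the surface tension. We only ask that $DV$ be Lipschitz and that the sum be uniformly convex in $\nabla\phi$. The linearised operator is therefore an elliptic system with rough random coefficients and arbitrary ellipticity ratio $\lambda$.

The paper has two parts. In the first we prove that $\sigma$ is \textit{smooth}, with
\begin{equation}\label{intro}
|D^k\sigma|\le (Ck)^{Ck}\qquad\text{for all }k\ge2,
\end{equation}
and that the same holds for the dependence on the potential. In the second we show for $d=2$ that the exponential moments of $\phi(x)-\phi(0)$ are those of a Gaussian variable, up to factors bounded uniformly in $x$.

Our starting point is the paper of Conlon, Giunti and Otto \cite{CGO}, which extends to systems the annealed Green function bounds of Delmotte and Deuschel \cite{DD}. As explained there, these questions go back to the Coulomb dipole gas, for which two methods are available. The renormalisation group (Gaw\c{e}dzki and Kupiainen \cite{GK}, Brydges and Yau \cite{BY}) gives very precise information, but only at very small activity. The convexity method of Naddaf and Spencer \cite{NS} reaches activities of order one, but it is essentially a theory of covariances. This leaves open whether the convex range is a single phase, or whether some higher derivative of the free energy can be singular inside it. The bounds of \cite{DD,CGO} do not decide this. The decay $|x|^{-d}$ is not summable, and first moment bounds do not control the products of Green functions which appear in higher derivatives.

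The regularity of $\sigma$ is also a long-standing question in the theory of interfaces, since $D\sigma$ is the nonlinearity in the hydrodynamic equation. Funaki and Spohn \cite{FS} proved that $\sigma\in C^{1,1}$, and $C^2$ regularity was posed as an open problem in \cite{Fu}. Armstrong and Wu \cite{AW} solved it, obtaining $\sigma\in C^{2,\beta}$ for $V\in C^{2,\gamma}$. Armstrong and Dario \cite{AD} then obtained $\sigma\in C^2$ for $V\in C^{1,1}$. Both works treat scalar fields. To our knowledge, further derivatives were known only for small perturbations of a Gaussian field, by the renormalisation group; see \cite{BY} and Adams, Buchholz, Koteck\'y and M\"uller \cite{ABKM}. The recent work \cite{BCS} goes in a different direction, that of scaling limits and covariances for non-convex potentials. For nonlinear equations with quenched random coefficients, higher regularity of the homogenised operator was studied by Armstrong, Ferguson and Kuusi \cite{AFK} and by Fischer and Neukamm \cite{FN}. Their linearised correctors need as many derivatives of the nonlinearity as one wants to obtain.

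We use no correctors and no homogenisation theory. Instead we pass to block variables, as in \cite{GK} and in the two-scale approach of \cite{GOVW}. The main observation is that, on a torus of side $L$, one blocking step on a scale \textit{polylogarithmic} in $L$ is enough. By Meyers' estimate the block Hamiltonian is then so close to a quadratic one that the logarithmic divergence of singular integrals on $\ell^\infty$ does no harm. This yields polynomials of degree $\log L$ which approximate $\sigma$ up to a negative power of $L$, and \eqref{intro} follows as in Bernstein's inverse theorems. We do not prove that $\sigma$ is real analytic.

Conlon and Spencer \cite{CS} proved for $d=2$, $m=1$ that the third derivative of $\rho\mapsto\log\langle e^{\rho(\phi(x)-\phi(0))}\rangle$ is bounded uniformly in $x$, for smooth potentials with $\lambda>\frac12$. They also considered complex $\rho$, which describes external charges in the dipole gas. Our second part removes the restrictions on $\lambda$ and $m$. The idea of combining singular integral estimates with a Langevin dynamics for this problem is theirs.

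\section{Notation and setting}
We fix $d\ge2$ and $Y=\R^m$, and use a scalar-like notation for systems. The side $L$ of the torus $\T_L=(\mathbb{Z}/L\mathbb{Z})^d$ is always a power of two. For $u:\T_L\to Y$ we set $\nabla u(x)=(u(x+e_i)-u(x))_{i\le d}\in Y^d$, and $\nabla^*$ is the adjoint of $\nabla$. The norms $\|\cdot\|_q$ refer to the counting measure, $q'$ is the dual exponent, and a dot between two fields includes the sum over the sites.

\medskip
{\bf Potentials.}\ \ We consider $V\in C^1(Y^d)$ such that
\begin{equation}\label{bdd}
|DV(P)-DV(P')|\le|P-P'|\qquad\text{for all }P,P'\in Y^d,
\end{equation}
and such that for some $\lambda\in(0,1)$, all $L$, all $A:\T_L\to Y^d$ and all $u:\T_L\to Y$,
\begin{equation}\label{KC}
\big(DV(A+\nabla u)-DV(A)\big)\cdot\nabla u\ge\lambda\|\nabla u\|_2^2 .
\end{equation}
As in \cite{CGO}, ellipticity is only required after summation. Thus \eqref{KC} is weaker than $D^2V\ge\lambda$. By Korn's inequality it also holds for uniformly convex functions of the symmetric gradient. We let $W\in C^1(Y^d)$ be any function satisfying \eqref{bdd} and $|DW|\le1$, and put $V_\theta=V+\theta W$ for $|\theta|\le\lambda/2$.

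\medskip
{\bf Ensemble and surface tension.}\ \ For $\zeta=(\xi,\theta)\in Y^d\times[-\frac\lambda2,\frac\lambda2]$ let
\begin{equation}\label{sigmaL}
\sigma_L(\zeta)=-L^{-d}\log\int_{\{\phi(0)=0\}}\exp\Big(-\sum_{x\in\T_L}V_\theta(\xi+\nabla\phi(x))\Big)\,d\phi ,
\end{equation}
and let $\langle\cdot\rangle_{L,\zeta}$ be the corresponding ensemble. The surface tension is $\sigma=\lim_{L\to\infty}\sigma_L$; the limit exists by Lemma \ref{rate} below.

The lattice dipole gas at inverse temperature $\beta$ and activity $z$ is, in its sine-Gordon representation, the case
\begin{equation}\label{dipole}
m=1,\qquad V(P)=\tfrac12|P|^2-z\sum_{i=1}^d\cos(\sqrt\beta P_i).
\end{equation}
Its pressure is $-\sigma$ at $\xi=0$, up to an additive constant. After rescaling $\phi$, conditions \eqref{bdd}--\eqref{KC} hold whenever $\beta|z|<1$.

\medskip
{\bf Standard tools.}\ \ Let $\langle\cdot\rangle$ have density proportional to $e^{-\mathcal H}$ on a Euclidean space, with $\mathcal H$ smooth, $D^2\mathcal H$ bounded and $D^2\mathcal H\ge M\ge c_0>0$ for a constant matrix $M$. We write $\kappa(X_0,\dots,X_k)$ for joint cumulants and use the following facts.
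\begin{itemize}
\item[(T1)] $\kappa(X,X)\le\langle DX\cdot M^{-1}DX\rangle$ (Brascamp--Lieb \cite{BL}). If $X$ is $\sqrt{c_0}$-Lipschitz, then $\langle|X-\langle X\rangle|^q\rangle^{1/q}\le Cq$ for all $q\ge1$ \cite{BGL}.
\item[(T2)] $\kappa(X,X')=\langle DX\cdot v\rangle$, where $(\mathcal L+D^2\mathcal H)v=DX'$ and the operator $\mathcal L=-\Delta+D\mathcal H\cdot D$, non-negative in $L^2(\langle\cdot\rangle)$, acts componentwise (Helffer--Sj\"ostrand \cite{HS}).
\item[(T3)] For a constant matrix $K>0$, the dynamics $d\eta=-KD\mathcal H(\eta)dt+\sqrt{2K}dB$ leaves $\langle\cdot\rangle$ invariant. From any starting point, expectations of Lipschitz functions converge to their equilibrium values \cite{BGL}.
\end{itemize}
The constants $C,c>0$ and those implicit in $\lesssim$ and $\simeq$ depend only on $d,m,\lambda$, unless stated otherwise.

\section{Main result and remarks}
\begin{theorem}\label{T1}
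Let $d\ge2$, $m\ge1$, and let $V$ satisfy \eqref{bdd}--\eqref{KC}. Then $\sigma$ is infinitely differentiable on $Y^d\times(-\frac\lambda4,\frac\lambda4)$, and on this set
\begin{equation}\label{gevrey}
|D^k\sigma(\xi,\theta)|\le(Ck)^{Ck}\qquad\text{for every }k\ge2 .
\end{equation}
\end{theorem}

\begin{theorem}\label{T2}
Let $d=2$, $m\ge 1$, and let $V$ satisfy \eqref{bdd}--\eqref{KC}. For $x\in\T_L$, $\xi\in Y^d$ and $\rho\in Y$ set
\[
\Gamma(\rho)=\log\big\langle e^{\rho\cdot(\phi(x)-\phi(0))}\big\rangle_{L,(\xi,0)} .
\]
\begin{itemize}
\item[(a)] We have $|D^3\Gamma(\rho)|\lesssim1$, uniformly in $\rho$, $x$, $\xi$ and $L$.
\item[(b)] Assume in addition that $V$ extends holomorphically to $\{|\operatorname{Im}P|<r_0\}$, with $|D^2V|\le M_0$ there. Then $\Gamma$ extends holomorphically to $\{|\operatorname{Im}\rho|<c\}$, and $|D^3\Gamma|\lesssim1$ on this set. Here the constants also depend on $r_0$ and $M_0$.
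\end{itemize}
\end{theorem}

\begin{corollary}\label{Cor}
Consider the dipole gas \eqref{dipole} in the range $\beta|z|<1$. In every dimension $d\ge2$, the pressure and the dielectric tensor $D_\xi^2\sigma|_{\xi=0}$ are smooth functions of $z$, locally of Gevrey class. If $d=2$ and $\rho\in\R$ satisfies $|\rho|\le c(\beta,z)$, then uniformly in $x$ and $L$
\begin{equation}\label{charge}
\big\langle e^{i\rho(\phi(x)-\phi(0))}\big\rangle=\exp\Big(-\frac{\rho^2}{2}\big\langle|\phi(x)-\phi(0)|^2\big\rangle+O(|\rho|^3)\Big).
\end{equation}
\end{corollary}

\begin{remark}
\begin{itemize}
\item[(i)] The smoothness in Theorem \ref{T1} is produced by the thermal noise. At zero temperature the surface tension equals $V$, by \eqref{KC}, and so need not be $C^2$.
\item[(ii)] The derivative $\partial_\theta\sigma$ is the thermodynamic limit of $\langle W(\xi+\nabla\phi(0))\rangle_{L,\zeta}$. Hence Theorem \ref{T1} also shows that these expectations depend smoothly on the tilt.
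\item[(iii)] The Gevrey order given by the proof depends on $\lambda$ through the Meyers exponent. We make no attempt to optimise it.
\end{itemize}
\end{remark}

The rest of the paper is arranged as follows. Section \ref{S4} contains the proof of Theorem \ref{T1}. In Step 1 we write the gradient of the block Hamiltonian as the divergence of a quasi-local flux. On the unit scale this flux is already smooth, and from then on it replaces the rough function $DV$. In Steps 2 and 3 we show that on scale $\ell$ the flux is affine up to an error $\ell^{-\alpha}$. Step 4 controls its dependence on $\zeta$. In Step 5, the core of the proof, we solve the Langevin dynamics of the block field by a contraction in $\ell^\infty$ and obtain polynomial approximations of $\sigma$. Step 6 converts these into \eqref{gevrey}. Section \ref{S5} derives Theorem \ref{T2} and Corollary \ref{Cor}, and the auxiliary lemmas are proved in the Appendix.

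\section{Proof of Theorem \ref{T1}}\label{S4}
Mollifying $V$ and $W$ preserves our assumptions and changes $\sigma_L$ by a uniformly small amount. Since the bounds \eqref{gevrey} pass to uniform limits, we may assume that $V$ and $W$ are smooth, with bounded derivatives of order at least two. No estimate will depend on this. Note that $V_\theta$ satisfies \eqref{bdd} with constant $\frac32$ and \eqref{KC} with constant $\frac\lambda2$.

Let $\ell\le L$ be a power of two and $N=L/\ell$. We identify $b\in\T_N$ with the block $\ell b+\{0,\dots,\ell-1\}^d$ and define
\[
Qu(b)=\ell^{-1-d/2}\sum_{x\in b}u(x).
\]
With this normalisation $QQ^*=\ell^{-2}$, and $\mathcal E=\ell^2Q^*Q$ is the operator of averaging over blocks. The Cauchy--Schwarz inequality and Poincar\'e's inequality in each block give
\begin{equation}\label{poinc}
\|\nabla Qu\|_2\lesssim\|\nabla u\|_2,\qquad\ell^{-2}\|u\|_2^2\lesssim\|\nabla u\|_2^2+\|Qu\|_2^2 .
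\end{equation}
For $A:\T_L\to Y^d$ and $\psi:\T_N\to Y$ we denote by $\langle\cdot\rangle_{A,\theta,\psi}$ the ensemble of fields $\phi:\T_L\to Y$ with Hamiltonian
\begin{equation}\label{H}
\mathcal H(\phi)=\sum_xV_\theta(A(x)+\nabla\phi(x))+\tfrac12\|\psi-Q\phi\|_2^2 .
\end{equation}
We say that a function of $\phi$ is \textit{attached to $b$} if it is $\ell^{-1}$-Lipschitz for $\|\cdot\|_2$ and only depends on the blocks within a fixed distance $C(d)$ of $b$. For instance, the components of $Q\phi(b)$ are attached to $b$.

We need four auxiliary results, whose proofs are given in the Appendix.

\begin{lemma}\label{decay}
The following hold for $\langle\cdot\rangle=\langle\cdot\rangle_{A,\theta,\psi}$, uniformly in $A,\theta,\psi,\ell$ and $L$.
\begin{itemize}
\item[(i)] If $X$ and $X'$ depend on two sets of blocks at distance $R$ in $\T_N$, then
\[
|\kappa(X,X')|\lesssim\ell^2e^{-cR}\langle\|DX\|_2^2\rangle^{1/2}\langle\|DX'\|_2^2\rangle^{1/2}.
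\]
\item[(ii)] If $k\ge1$ and $X_i$ is attached to $b_i$ for $0\le i\le k$, then
\[
|\kappa(X_0,\dots,X_k)|\le(Ck)^{Ck}\exp\big(-\tfrac ck\diam\{b_0,\dots,b_k\}\big).
\]
In particular, the sum of these bounds over $b_1,\dots,b_k$, with weight $\prod_i(1+|b_i-b_0|)$, is at most $(Ck)^{Ck}$.
\end{itemize}
\end{lemma}

The second lemma is a version of Meyers' estimate \cite{Me}. For $\mu\in[0,1]$ let $\D u=(\nabla u,\mu u)$. Let $E$ be the range of $\D$ and $\Pi$ the orthogonal projection onto $E$.

\begin{lemma}\label{meyers}
For every $\Lambda\ge1$ there is $p=p(d,m,\Lambda)\in(2,3]$ with the following property. Let $a(t)$ be a continuous family of real or complex operators, with norm at most $\Lambda$ on every $\ell^q$, and such that $\operatorname{Re}(\bar w\cdot a(t)w)\ge\Lambda^{-1}\|w\|_2^2$ for $w\in E$. Then the solution of $\dot w=-\Pi a w+\Pi h$, $w(0)=0$, satisfies for every $T$
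\[
\sup_{t\le T}\|w(t)\|_q\le C(d,m,\Lambda)\sup_{t\le T}\|h(t)\|_q,\qquad q\in\{p,p'\}.
\]
\end{lemma}

\begin{lemma}\label{log}
Let $\bar H$ be a symmetric convolution operator on $\T_N$, $N\ge 2$, whose kernel satisfies $|\bar H(b)|\lesssim e^{-c|b|}$, and assume $v\cdot\bar Hv\simeq\|\nabla v\|_2^2$. Then, with $\bar H^{-1}$ the inverse on fields of mean zero,
\[
\|\nabla\bar H^{-1}\nabla^*h\|_\infty\lesssim(\log N)\|h\|_\infty .
\]
\end{lemma}

\begin{lemma}\label{rate}
The limit $\sigma$ exists, and $|\sigma-\sigma_L|\lesssim L^{-1}\log L$ for $L\ge2$.
\end{lemma}

\medskip
{\sc Step 1: The block Hamiltonian and its flux.}
For constant $A=\xi$ set $H_\ell(\zeta,\psi)=-\log\int e^{-\mathcal H}d\phi$. This function does not change if a constant is added to $\psi$, and neither does the expectation of any function of $\nabla\phi$. Integrating \eqref{H} in $\psi$, we find for such a function $X$
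\begin{equation}\label{mixture}
\langle X\rangle_{L,\zeta}=\frac{\int\langle X\rangle_{\xi,\theta,\psi}\,e^{-H_\ell(\zeta,\psi)}d\psi}{\int e^{-H_\ell(\zeta,\psi)}d\psi},
\end{equation}
where the integrals run over fields $\psi$ of mean zero. In Steps 1--3 the parameter $\zeta$ is fixed and $D$ denotes the derivative in $\psi$. We have
\begin{equation}\label{DH}
DH_\ell=\psi-\langle Q\phi\rangle,\qquad D^2H_\ell=\mathrm{id}-\kappa(Q\phi,Q\phi).
\end{equation}

We next construct a right inverse $\mathcal P$ of $Q$ which commutes with translations by blocks and satisfies
\begin{equation}\label{P}
\nabla\mathcal Pv=\sum_eg_e\,\nabla v(e),\qquad|g_e|\lesssim\ell^{-d/2}.
\end{equation}
Here $e=(b,i)$ runs over the edges of $\T_N$, $\nabla v(e)=v(b+e_i)-v(b)$, and $g_e:\T_L\to\R^d$ is supported within a bounded number of blocks of $b$. For $\ell=1$ take $\mathcal P=\mathrm{id}$. Otherwise let $\mathcal P_0v$ be the multilinear interpolation of the values $\ell^{1-d/2}v(b)$ at the points $\ell b$. It satisfies \eqref{P}, and $Q\mathcal P_0v(b)$ is a convex combination of values of $v$ near $b$. Hence $v-Q\mathcal P_0v$ is a local linear combination of $\nabla v$ with bounded coefficients. Choose a bump $\beta_b$ supported in $b$, with $Q\beta_b(b)=1$ and $|\nabla\beta_b|\lesssim\ell^{-d/2}$, and put $\mathcal Pv=\mathcal P_0v+\sum_b(v-Q\mathcal P_0v)(b)\beta_b$.

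Define the flux
\[
J_\ell(e;\zeta,\psi)=\langle X_e\rangle_{\xi,\theta,\psi},\qquad X_e=\sum_xg_e(x)\cdot DV_\theta(A(x)+\nabla\phi(x))\in Y.
\]
The identity $\langle D_\phi\mathcal H\cdot\mathcal Pv\rangle=0$, together with \eqref{DH} and \eqref{P}, shows that
\begin{equation}\label{flux}
DH_\ell=\nabla^*J_\ell .
\end{equation}
Up to a factor $C\ell$, the observable $X_e$ is attached to $b$. Since $J_\ell$ is invariant under adding constants to $\psi$, its derivatives are
\begin{equation}\label{DJ}
D^kJ_\ell(e)[v_1,\dots,v_k]=\sum_{b_1,\dots,b_k}\kappa\big(X_e,Q\phi(b_1),\dots,Q\phi(b_k)\big)\prod_{i=1}^k\big(v_i(b_i)-v_i(b)\big).
\end{equation}

Moreover, uniformly in all parameters,
\begin{equation}\label{convex}
D^2H_\ell[v,v]\simeq\|\nabla v\|_2^2 .
\end{equation}
Indeed, \eqref{DH}, (T1) and \eqref{poinc} give
\[
D^2H_\ell[v,v]\ge\min_u\big(\tfrac\lambda2\|\nabla u\|_2^2+\|v-Qu\|_2^2\big)\gtrsim\|\nabla v\|_2^2 .
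\]
For the upper bound, substitute $\phi\to\phi+t\mathcal Pv$ in the integral defining $H_\ell(\psi+tv)$ and differentiate twice. Dropping the variance term, which has a negative sign, we obtain $D^2H_\ell[v,v]\le\frac32\|\nabla\mathcal Pv\|_2^2\lesssim\|\nabla v\|_2^2$.

\medskip
{\sc Step 2: A bound on third cumulants.}
Consider first $\ell=1$, and call the block field $\chi$. In \eqref{DJ} we write each difference as a sum of gradients along a shortest path. By Lemma \ref{decay} and Minkowski's inequality, $DJ_1(\chi)[v]=a_1(\chi)\nabla v$ for an operator $a_1(\chi)$, and for every $q\in[1,\infty]$
\begin{equation}\label{unit}
\|a_1(\chi)h\|_q\lesssim\|h\|_q,\qquad\|D^2J_1(\chi)[v,w]\|_q\lesssim\|\nabla v\|_{2q}\|\nabla w\|_{2q}.
\end{equation}
The second bound is the one that $DV$ itself may fail to satisfy.

Now let either $\mu=0$, or $\mu=\ell^{-1}$ with $\ell\ge2$. Put $\gamma=(1-\mu^2)^{-1}$. For a source $f$, let $\langle\cdot\rangle^f$ be the ensemble of $\eta=\D\chi\in E$ with Hamiltonian
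\[
H_1(\chi)+\tfrac\gamma2\|\mu\mathcal E\chi\|_2^2-f\cdot\eta .
\]
By \eqref{flux}, the gradient of this Hamiltonian on $E$ is $\Pi(\mathcal J(\eta)-f)$, where $\mathcal J(\eta)=(J_1(\chi),\gamma\mu\mathcal E\chi)$. By \eqref{unit}, \eqref{convex} and \eqref{poinc}, the derivative of $\mathcal J$ is given by an operator $a(\eta)$ which satisfies the assumptions of Lemma \ref{meyers} with $\Lambda\lesssim1$. Let $p\in(2,3]$ be the corresponding exponent. We claim that for $X=g\cdot\eta$ and for $X=g\cdot\mathcal J(\eta)$,
\begin{equation}\label{third}
\big|D_f^2\langle X\rangle^f[f_1,f_2]\big|\lesssim\|g\|_p\|f_1\|_p\|f_2\|_p .
\end{equation}

To see this, consider the dynamics
\begin{equation}\label{langevin}
d\eta=-\Pi(\mathcal J(\eta)-f)\,dt+\sqrt2\,\Pi\,dB,\qquad\eta(0)=0 .
\end{equation}
For fixed noise, the derivatives $w_i=D_f\eta[f_i]$ and $w_{12}=D_f^2\eta[f_1,f_2]$ vanish at $t=0$ and solve
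\[
\dot w_i=-\Pi a(\eta)w_i+\Pi f_i,\qquad\dot w_{12}=-\Pi a(\eta)w_{12}-\Pi D^2\mathcal J(\eta)[w_1,w_2].
\]
Lemma \ref{meyers} gives $\|w_i\|_p\lesssim\|f_i\|_p$. Since $p\le3$ we have $2p'\ge p$, so that by \eqref{unit}
\[
\|D^2\mathcal J[w_1,w_2]\|_{p'}\lesssim\|w_1\|_p\|w_2\|_p\lesssim\|f_1\|_p\|f_2\|_p .
\]
By Lemma \ref{meyers} again, $\|w_{12}\|_{p'}$ obeys the same bound. Hence the second derivative of $X(\eta(t))$ in $f$ is bounded as in \eqref{third}, for every $t$ and every noise. The resulting bound on second differences survives taking the expectation and letting $t\to\infty$. By (T3) this proves \eqref{third}.

\medskip
{\sc Step 3: On large scales the flux is almost affine.}
Let $\alpha=d(\frac12-\frac1p)>0$. We show that for $\ell\ge2$ and every $\psi$,
\begin{equation}\label{small}
\|D^2J_\ell(\psi)[v,w]\|_\infty\lesssim\ell^{-\alpha}\|\nabla v\|_\infty\|\nabla w\|_\infty .
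\end{equation}
Take $\mu=\ell^{-1}$ in Step 2. Since $QQ^*+\gamma^{-1}=1$, we have
\[
e^{-\frac12\|\psi-Q\phi\|_2^2}=\mathrm{const}\int e^{-\frac12\|\chi-\phi\|_2^2-\frac\gamma2\|\psi-Q\chi\|_2^2}\,d\chi .
\]
We insert this in the definition of $J_\ell$ and integrate first in $\phi$. As $\|Q\chi\|_2=\|\mu\mathcal E\chi\|_2$, this yields
\[
J_\ell(e;\psi)=\langle g_e\cdot J_1(\chi)\rangle^f,\qquad f=(0,\gamma\ell Q^*\psi).
\]
For the indicator $\delta_b$ of a site of $\T_N$ we have $\|\ell Q^*\delta_b\|_p=\ell^{-\alpha}$, and $\|g_e\|_p\lesssim\ell^{-\alpha}$ by \eqref{P}. Thus \eqref{third} and Lemma \ref{decay} give
\[
|\kappa(X_e,Q\phi(b_1),Q\phi(b_2))|\lesssim\min\big\{\ell^{-3\alpha},\ \ell\,e^{-c\diam\{b,b_1,b_2\}}\big\}.
\]
Summing in \eqref{DJ}, we obtain \eqref{small} with the constant $\ell^{-3\alpha}(\log\ell)^C\lesssim\ell^{-\alpha}$.

\medskip
{\sc Step 4: Dependence on the parameters.}
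From now on we fix $\zeta_0=(\xi_0,\theta_0)$ with $|\theta_0|<\lambda/4$, and let $|\zeta-\zeta_0|\le\lambda/4$ and $\ell\ge2$. Besides $J=J_\ell$ we consider
\[
O(\zeta,\psi)=\Big\langle\ell^{-d}\sum_{x\in b}(DV_\theta,W)(A(x)+\nabla\phi(x))\Big\rangle_{\xi,\theta,\psi},\qquad b=0.
\]
By \eqref{mixture} and translation invariance, $D\sigma_L(\zeta)$ is the average of $O(\zeta,\cdot)$ with respect to $e^{-H_\ell(\zeta,\cdot)}$. As in \eqref{DJ}, $O$ is $\ell^C$-Lipschitz in $\psi$ for the norm $\|\nabla\psi\|_\infty$.

We cannot differentiate in $\xi$ directly, because we have no control on $D^3V$. Instead we move the change of tilt into $\psi$. Let $X$ be the observable defining $J(e)$ or $O$, and let $b$ be its block. Put
\[
u_b(x)=\sum_{i=1}^d(\xi-\xi_0)_i\,[x_i-\ell b_i],
\]
where $[\,\cdot\,]$ is the representative in $[-L/2,L/2)$. The substitution $\phi\to\phi-u_b$ gives
\[
\langle X\rangle_{\xi,\theta,\psi}=\langle X\rangle_{\xi-\nabla u_b,\theta,\psi+Qu_b},
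\]
where $X$ is always evaluated with the field $A$ of the ensemble. We define $\tilde J(e;\zeta,\psi)$ and $\tilde O(\zeta,\psi)$ as
\[
\langle X\rangle_{\xi_0,\theta,\psi+Qu_b}.
\]
They agree with $J$ and $O$ at $\zeta=\zeta_0$.

The field $\xi-\nabla u_b-\xi_0$ has size at most $CL$, and it is supported on the seams opposite to $b$, at least $N/2-C$ blocks away from the support of $X$. Interpolate $A$ linearly between $\xi_0$ and $\xi-\nabla u_b$. Along this path, the derivative of $\langle X\rangle$ is the covariance of $X$ with an $L^C$-Lipschitz function of the field near the seams. By Lemma \ref{decay} (i), for $N\ge C$ and all $\psi$,
\begin{equation}\label{seam}
\|J-\tilde J\|_\infty+|O-\tilde O|\lesssim L^Ce^{-cN}.
\end{equation}

In the definition of $\tilde J$ and $\tilde O$, the Hamiltonian is affine in $(\xi,\theta,\psi)$, up to a term independent of $\phi$. Also, $X$ is affine in $\theta$ and independent of $\xi$. A derivative in direction $(\delta\xi,\delta\theta,\delta\psi)$ therefore either falls on $X$, or adds to the cumulant the argument
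\[
\sum_{b'}\Big((v(b')-v(b))\cdot Q\phi(b')-\delta\theta\sum_{x\in b'}W(\xi_0+\nabla\phi(x))\Big).
\]
Here $v$ is the variation of $\psi+Qu_b$, so that $|v(b')-v(b)|\lesssim|b'-b|(\|\nabla\delta\psi\|_\infty+\ell^{d/2}|\delta\xi|)$. The sum involving $W$ is attached to $b'$ up to a factor $\ell^C$. By Lemma \ref{decay} (ii), the derivatives in $(\zeta,\psi)$, measured in the norm $|\delta\zeta|+\|\nabla\delta\psi\|_\infty$, satisfy
\begin{equation}\label{crude}
\|D^k\tilde J\|_\infty+|D^k\tilde O|\le(\ell k)^{Ck},\qquad k\ge1 .
\end{equation}

\medskip
{\sc Step 5: Approximation by polynomials.}
We show that there are $s,n_0\lesssim1$ with the following property. For every $n\ge n_0$ there is a polynomial $P_n$ of degree at most $n$ such that
\begin{equation}\label{approx}
|\sigma-P_n|\lesssim2^{-n/2}\qquad\text{on }B_n:=\{|\zeta-\zeta_0|\le n^{-s}\},
\end{equation}
and $|D^jP_n(\zeta_0)|\le n^{Cj}$ for $j\ge2$. We choose
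\[
L=2^n,\qquad n^{3/\alpha}\le\ell<2n^{3/\alpha},\qquad T=n^2 .
\]
In particular $\ell\le n^C$ and $N\ge2^{n/2}$.

\smallskip
\textit{The reference operator.} Let $\bar H=D_\psi^2H_\ell(\zeta_0,0)=\nabla^*D_\psi J(\zeta_0,0)$. At $\psi=0$ the ensemble is invariant under translations by blocks. Hence $\bar H$ is a convolution operator, and $\nabla^*J(\zeta_0,0)=0$. By \eqref{DH}, \eqref{convex} and Lemma \ref{decay}, it satisfies the assumptions of Lemma \ref{log}.

Let $\psi_t$ be the stationary solution, among fields of mean zero, of
\begin{equation}\label{coarse}
d\psi=-\bar H^{-1}\nabla^*J(\zeta,\psi)\,dt+\sqrt2\,\bar H^{-1/2}dB .
\end{equation}
By \eqref{flux} and (T3), its law is proportional to $e^{-H_\ell(\zeta,\cdot)}$. Translation invariance gives $\mathbb E\nabla\psi_t=0$, so that $\mathbb E\|\nabla\psi_t\|_2^2\lesssim N^d$ by \eqref{convex} and (T1).

With the same noise, let $dU=-U\,dt+\sqrt2\,\bar H^{-1/2}dB$, $U_0=0$. Each component of $\nabla U$ is an Ornstein--Uhlenbeck process of bounded variance. Therefore the event
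\[
\mathcal G=\Big\{\sup_{t\le T}\|\nabla U_t\|_\infty\le n\Big\},
\]
which does not depend on $\zeta$, satisfies $\mathbb P(\mathcal G^c)\lesssim N^dTe^{-cn^2}\lesssim e^{-cn^2/2}$.

\smallskip
\textit{The contraction.} We work on $\mathcal G$, in the space of continuous paths of mean-zero fields on $[0,T]$, with norm $\|\psi\|=\sup_t\|\nabla\psi_t\|_\infty$. Define
\[
\Phi(\zeta,\psi)_t=U_t-\int_0^te^{-(t-t')}\bar H^{-1}\nabla^*\big(\tilde J(\zeta,\psi_{t'})-J(\zeta_0,0)-D_\psi J(\zeta_0,0)\psi_{t'}\big)\,dt' .
\]
A fixed point of $\Phi(\zeta,\cdot)$ solves \eqref{coarse} with $\tilde J$ in place of $J$ and zero initial datum. By Lemma \ref{log}, \eqref{small} and \eqref{crude},
\[
\|D_\psi\Phi(\zeta,\psi)\|\lesssim n\big(\ell^{-\alpha}\|\psi\|+\ell^C|\zeta-\zeta_0|\big),\qquad\|\Phi(\zeta,0)-U\|\lesssim n\ell^C|\zeta-\zeta_0| .
\]
Recall that $\ell^{-\alpha}\le n^{-3}$. So if $|\zeta-\zeta_0|\le n^{-C_1}$, with $C_1$ and $n_0$ large, then $\Phi(\zeta,\cdot)$ maps the ball $\{\|\psi\|\le3n\}$ into its interior, and $\|D_\psi\Phi\|\le\frac18$ on this ball. Let $\tilde\psi(\zeta)$ be the fixed point. By the implicit function theorem it is smooth in $\zeta$. We set
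\[
F(\zeta)=\mathbb E\big[\tilde O(\zeta,\tilde\psi_T(\zeta))\,\big|\,\mathcal G\big].
\]

\smallskip
\textit{$F$ is close to $D\sigma_L$.} On $\mathcal G$ the difference $\delta=\psi-\tilde\psi$ satisfies, by \eqref{convex} and \eqref{seam},
\[
\tfrac12\tfrac{d}{dt}\,\delta\cdot\bar H\delta=-\nabla\delta\cdot\big(J(\zeta,\psi)-\tilde J(\zeta,\tilde\psi)\big)\le-c\|\nabla\delta\|_2^2+CL^Ce^{-cN}\|\nabla\delta\|_2 .
\]
Hence $\|\nabla\delta_T\|_2\lesssim e^{-cT}\|\nabla\psi_0\|_2+L^Ce^{-cN}$. Now $D\sigma_L(\zeta)=\mathbb E\,O(\zeta,\psi_T)$. Since $O$ is $\ell^C$-Lipschitz, conditioning on $\mathcal G$ changes this expectation by at most $C\ell^CN^{d/2}\mathbb P(\mathcal G^c)^{1/2}$. Using \eqref{seam} once more, we conclude that for $n\ge n_0$
\begin{equation}\label{close}
|D\sigma_L(\zeta)-F(\zeta)|\lesssim L^C\big(e^{-cn^2}+e^{-cN}\big)\lesssim2^{-n}.
\end{equation}

\smallskip
\textit{Derivatives of $F$.} We claim that for $|\zeta-\zeta_0|<n^{-C_1}$,
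\begin{equation}\label{DF}
|D^jF(\zeta)|\le n^{C_2j},\qquad1\le j\le n .
\end{equation}
Fix $\zeta$ and a noise in $\mathcal G$. By \eqref{crude} and Lemma \ref{log}, the derivatives of $\Phi$ and $\tilde O$ of order $1\le j\le n$ are at most $n^{Cj}$. Replace $\Phi$ and $\tilde O$ by their Taylor polynomials of degree $n$ at $(\zeta,\tilde\psi(\zeta))$. This does not change the derivatives of order at most $n$ of $\tilde O(\cdot,\tilde\psi_T(\cdot))$ at $\zeta$.

The Taylor polynomials extend to complex increments $(\delta\zeta,\delta\psi)$, which costs at most a factor $2^j$ in the norm of the term of degree $j$. Let $r=n^{-C_3}$ with $C_3$ large, and let $|\delta\zeta|\le r^2$. Then the polynomial map is a $\frac12$-contraction of the complex ball $\{\|\delta\psi\|\le r\}$ into itself, so that its fixed point is holomorphic in $\delta\zeta$. At this fixed point, the Taylor polynomial of $\tilde O$ differs from its constant term by at most $1$. Cauchy's estimates bound the $j$-th derivative by $j^jr^{-2j}$. Averaging over the noise gives \eqref{DF}.

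\smallskip
Finally let $s=\max\{C_1,C_2\}+1$, and let $R$ be the Taylor polynomial of degree $n-1$ of $F$ at $\zeta_0$. By \eqref{DF}, $|F-R|\le(n^{C_2-s})^n\le2^{-n}$ on $B_n$. In view of \eqref{close} and Lemma \ref{rate}, the polynomial
\[
P_n(\zeta)=\sigma_L(\zeta_0)+\int_0^1R\big(\zeta_0+t(\zeta-\zeta_0)\big)\cdot(\zeta-\zeta_0)\,dt
\]
has the required properties.

\medskip
{\sc Step 6: Conclusion.}
We use Kellogg's form of Markov's inequality \cite{Ke}: a polynomial $P$ of degree $n$ satisfies $\sup|DP|\le n^2\varrho^{-1}\sup|P|$ on any ball of radius $\varrho$. By \eqref{approx}, for all $j\ge0$,
\begin{equation}\label{tele}
\sup_{B_{n+1}}|D^j(P_{n+1}-P_n)|\lesssim2^{-n/2}(n+1)^{(s+2)j}.
\end{equation}
Therefore $A_j(\zeta_0):=\lim_nD^jP_n(\zeta_0)$ exists, and for $j\ge2$
\begin{equation}\label{Aj}
|A_j(\zeta_0)|\le n_0^{Cj}+C\sum_{n\ge n_0}2^{-n/2}(n+1)^{(s+2)j}\le(Cj)^{Cj}.
\end{equation}

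Fix $K\ge2$. Summing \eqref{tele} we also obtain
\[
\sup_{B_n}|D^KP_n|\le C_K,\qquad|D^jP_n(\zeta_0)-A_j(\zeta_0)|\le C_K2^{-n/4}\quad\text{for }j<K.
\]
For $\zeta\in B_n\setminus B_{n+1}$ we have $2^{-n/4}\le C_K|\zeta-\zeta_0|^K$. Taylor's formula for $P_n$ and \eqref{approx} thus give, on all of $B_{n_0}$,
\[
\Big|\sigma(\zeta)-\sum_{j<K}\frac1{j!}A_j(\zeta_0)(\zeta-\zeta_0)^{j}\Big|\le C_K|\zeta-\zeta_0|^K .
\]
The constants do not depend on $\zeta_0$. Hence the $K$-th finite differences of $\sigma$ with step $h$ are uniformly $O(|h|^K)$, and so the distributional derivatives of order $K$ are bounded. Since $K$ is arbitrary, $\sigma$ is smooth. The last display then identifies $D^j\sigma(\zeta_0)=A_j(\zeta_0)$, and \eqref{Aj} is \eqref{gevrey}. \qed

\section{Proof of Theorem \ref{T2} and Corollary \ref{Cor}}\label{S5}
{\sc Proof of Theorem \ref{T2}.}
We may assume $x\ne0$. Let $G$ be the Green function of $\nabla^*\nabla$ on $\T_L$, and $f_x=\nabla(G(\cdot-x)-G)$, so that $u(x)-u(0)=f_x\cdot\nabla u$. Since $|\nabla G(y)|\lesssim(1+|y|)^{-1}$ in two dimensions,
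\begin{equation}\label{fx}
\|f_x\|_p\le C(p)\qquad\text{for every }p>2,\text{ uniformly in }x\text{ and }L.
\end{equation}

{\sc Step 1: Real exponents.} For fixed $L$ the derivatives of $\Gamma$ converge under mollification of $V$, so we may assume that $V$ is smooth. Up to an additive constant, the field $\chi$ with Hamiltonian $H_1$ is the sum of $\phi$ and of independent standard Gaussian vectors. Hence the logarithmic Laplace transform of $\chi(x)-\chi(0)$ is $\Gamma(\rho)+|\rho|^2$. In the notation of Step 2 of Section \ref{S4}, with $\mu=0$, this gives
\[
D\Gamma(\rho)+2\rho=\langle f_x\cdot\nabla\chi\rangle^{f},\qquad f=\rho\otimes f_x .
\]
Part (a) now follows from \eqref{third} and \eqref{fx}.

\medskip
{\sc Step 2: Complex exponents.} By Cauchy's estimates, $|D^3V|\lesssim1$ on the strip $\{|\operatorname{Im}P|\le r_0/2\}$. So there is $r_1\gtrsim1$, $r_1\le r_0/2$, such that $|D^2V(P)-D^2V(\operatorname{Re}P)|\le\lambda/2$ whenever $|\operatorname{Im}P|\le r_1$. By \eqref{KC}, multiplication by $D^2V(A)$ then satisfies the assumptions of Lemma \ref{meyers}, for every complex field $A$ with $\|\operatorname{Im}A\|_\infty\le r_1$.

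Let $\eta^\rho$ solve \eqref{langevin} with $\mu=0$, $\mathcal J(\eta)=DV(\xi+\eta)$ and $f=\rho\otimes f_x$, where $\rho$ is now complex. The difference $w=\eta^\rho-\eta^{\operatorname{Re}\rho}$ solves
\[
\dot w=-\Pi aw+i\,\Pi(\operatorname{Im}\rho\otimes f_x),\qquad a=\int_0^1D^2V(\xi+\eta^{\operatorname{Re}\rho}+\tau w)\,d\tau .
\]
As long as $\|w\|_\infty\le r_1$, Lemma \ref{meyers} and \eqref{fx} yield $\|w\|_\infty\le\|w\|_p\lesssim|\operatorname{Im}\rho|$. For $|\operatorname{Im}\rho|<c$ the solution therefore stays in the strip for all times, and it depends holomorphically on $\rho$.

The functions $\rho\mapsto\mathbb E[f_x\cdot\eta^\rho(t)]$ are holomorphic and, for fixed $L$, locally bounded uniformly in $t$. The argument for \eqref{third} applies without change and bounds their second derivatives by $C\|f_x\|_p^3$. For real $\rho$ they converge to $D\Gamma(\rho)$ as $t\to\infty$, by (T3). By Vitali's theorem they converge on all of $\{|\operatorname{Im}\rho|<c\}$. The limit extends $D\Gamma$, and hence $\Gamma$, with $|D^3\Gamma|\lesssim1$. \qed

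\medskip
{\sc Proof of Corollary \ref{Cor}.}
Fix $z_0$ with $\beta|z_0|<1$, and rescale $\phi$ so that \eqref{bdd}--\eqref{KC} hold at $z=z_0$. Theorem \ref{T1}, with $W$ a small multiple of the cosine term, gives the first statement near $z_0$. The potential \eqref{dipole} is entire, and its Hessian is bounded on strips, so Theorem \ref{T2} (b) applies. By the identity theorem, $e^{\Gamma(\rho)}=\langle e^{\rho(\phi(x)-\phi(0))}\rangle$ also for complex $\rho$. Since $\Gamma(0)=\Gamma'(0)=0$, Taylor's formula gives \eqref{charge}. \qed

\section{Appendix}
{\sc Proof of Lemma \ref{decay}.}
Put $\|u\|_{(\ell)}^2=\|\nabla u\|_2^2+\ell^{-2}\|u\|_2^2$. By \eqref{KC} and \eqref{poinc}, $D^2\mathcal H[u,u]\gtrsim\|u\|_{(\ell)}^2$. Let $\omega$ be $\varepsilon/\ell$ times the distance to the set of sites on which $X'$ depends. Then
\begin{align*}
\nabla_i(e^{\pm\omega}u)(x)&=e^{\pm\omega(x)}\big(\nabla_iu(x)+O(\varepsilon/\ell)|u(x+e_i)|\big),\\
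Q(e^{\pm\omega}u)(b)&=e^{\pm\omega(\ell b)}\big(Qu(b)+O(\varepsilon/\ell)\|u\|_{\ell^2(b)}\big).
\end{align*}
Hence $D^2\mathcal H[e^\omega u,e^{-\omega}u]\gtrsim\|u\|_{(\ell)}^2$ for a small $\varepsilon\gtrsim1$. We test the equation in (T2) with $e^{2\omega}v$. Since $\mathcal L$ is non-negative and commutes with the weight, and $\omega=0$ on the support of $DX'$, we get
\[
\ell^{-2}\langle\|e^\omega v\|_2^2\rangle\lesssim\langle\|DX'\|_2\|e^\omega v\|_2\rangle .
\]
As $\omega\ge cR-C$ on the support of $DX$, this proves (i).

For (ii) we may assume that the $X_i$ are centred. Among the distances of the $b_i$ from a suitable one of them there is a gap of size at least $R=\diam\{b_0,\dots,b_k\}/k$. We can thus split the indices into two non-empty sets $I$ and $I^c$ whose blocks are at distance at least $R$. Write $X_S=\prod_{i\in S}X_i$. By (T1) with $c_0\simeq\ell^{-2}$, H\"older's inequality and (i),
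\[
\langle|X_S|\rangle\le(Ck)^{|S|},\qquad\big|\langle X_S\rangle-\langle X_{S\cap I}\rangle\langle X_{S\setminus I}\rangle\big|\le(Ck)^{|S|+2}e^{-cR}.
\]
The cumulant equals $\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\prod_{S\in\pi}\langle X_S\rangle$, the sum running over at most $(k+1)^{k+1}$ partitions. If each $\langle X_S\rangle$ is replaced by $\langle X_{S\cap I}\rangle\langle X_{S\setminus I}\rangle$, we obtain a mixed cumulant of two independent families, which vanishes. This gives the pointwise bound. The summed bound follows, since $\frac1k\diam\{b_0,\dots,b_k\}\ge\frac1{k^2}\sum_i|b_i-b_0|$. \qed

\medskip
{\sc Proof of Lemma \ref{meyers}.}
The projection $\Pi$ is a Fourier multiplier whose symbol satisfies Mikhlin's condition uniformly in $\mu$. By the multiplier theorem and de Leeuw's restriction theorem \cite{Gr}, it is bounded on $\ell^q(\T_L)$ for $1<q<\infty$, uniformly in $L$ and $\mu$. (For $\mu=0$ pass to the limit $\mu\downarrow0$.)

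Let $\tau=\Lambda^{-3}$ and $S(t)=\Pi-\tau\Pi a(t)\Pi$. On $\ell^2$ the norm of $S(t)$ is at most $(1-\Lambda^{-4})^{1/2}$. On $\ell^4$ and $\ell^{4/3}$ it is bounded by a constant. By the Riesz--Thorin theorem there are $p\in(2,3]$ and $\vartheta<1$ such that the norm is at most $\vartheta$ on $\ell^p$ and $\ell^{p'}$. Since $w(t)\in E$, the equation reads $\dot w=-\tau^{-1}(w-Sw)+\Pi h$. Duhamel's formula then gives
\[
\sup_{t\le T}\|w\|_q\le\vartheta\sup_{t\le T}\|w\|_q+\tau\sup_{t\le T}\|\Pi h\|_q,\qquad q\in\{p,p'\},
\]
and we absorb the first term on the right. \qed

\medskip
{\sc Proof of Lemma \ref{log}.}
For $k\in[-\pi,\pi]^d$ let $\hat H(k)=\sum_b\bar H(b)e^{-ik\cdot b}$, where $b$ runs over representatives of minimal norm. All derivatives of $\hat H$ are bounded, and $\hat H(k)\simeq|k|^2$ on the dual lattice $\frac{2\pi}N\mathbb Z^d$. Evaluating at $k=0$ and $k=2\pi e_i/N$ shows that $|\nabla\hat H(0)|\lesssim1/N$, and hence $|\nabla\hat H(k)|\lesssim|k|+1/N$. Comparing with the nearest point of the dual lattice, we find $|\hat H(k)^{-1}|\lesssim|k|^{-2}$ for $|k|\ge C/N$. In this region the symbol $M(k)$ of $\nabla\bar H^{-1}\nabla^*$ therefore satisfies $|D^jM(k)|\le C_j|k|^{-j}$.

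A smooth dyadic partition of unity splits $M$ into $O(\log N)$ pieces supported in this region, and a remainder. Each piece has a kernel on $\mathbb Z^d$ of bounded $\ell^1$ norm, and so does its periodisation. The remainder is a bounded multiplier supported on boundedly many points of the dual lattice. It is therefore bounded on $\ell^\infty$ as well. \qed

\medskip
{\sc Proof of Lemma \ref{rate}.}
We compare two Hamiltonians for fields on $\{0,\dots,2L-1\}^d$. The first, $H'$, is the one in \eqref{sigmaL} for $\T_{2L}$, plus $\frac12|\phi(0)|^2$. The second, $H''$, is the sum of the analogous Hamiltonians of the $2^d$ subcubes of side $L$, each closed up to a torus. Up to additive constants $O(1)$, the logarithms of their partition functions are $-(2L)^d\sigma_{2L}$ and $-(2L)^d\sigma_L$. By Jensen's inequality, the difference of these logarithms is bounded by the larger of the two values of $|\langle H'-H''\rangle|$ in the two ensembles.

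In both ensembles $\phi(x)$ is centred, by translation invariance of the gradients. By (T1) its variance is at most $C\log L$. Apart from $2^d-1$ quadratic terms, $H'-H''$ consists of $O(L^{d-1})$ terms $V_\theta(\xi+P')-V_\theta(\xi+P'')$, where $P'$ and $P''$ are made of differences of values of $\phi$. The terms linear in $P'$ and $P''$ have mean zero, so by \eqref{bdd} each expectation is $O(\log L)$. Thus $|\sigma_{2L}-\sigma_L|\lesssim L^{-1}\log L$, and it remains to sum over dyadic $L$. \qed

\end{document}
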